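\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\sB{\mathcal{B}}
\newcommand\sC{\mathcal{C}}
\newcommand\sG{\mathcal{G}}
\newcommand\sM{\mathcal{M}}
\newcommand\sY{\mathcal{Y}}
\newcommand\fS{\mathfrak{S}}
\newcommand\su{\mathfrak{su}}
\newcommand\eps{\varepsilon}
\newcommand\SW{\mathit{SW}}
\newcommand\vol{\operatorname{vol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Basic classes and the geography of minimal four-manifolds]
{The convex hull of the basic classes and the geography of minimal smooth four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

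\begin{abstract}
Let $X$ be a closed, oriented, smooth four-manifold with $H_1(X;\ZZ)=0$, $b^+>1$, and a non-zero Seiberg--Witten invariant. We prove that $c_1^2(X)\ge0$ unless two basic classes differ by a class of square $-4$. This is a smooth counterpart of Taubes' inequality for minimal symplectic manifolds. More precisely, the maximum of the intersection form on the convex hull of the basic classes equals $c_1^2(X)+r$, where $r$ counts a collection of orthogonal exceptional classes. The proof uses non-abelian monopoles with two spinors and requires no gluing theory. For manifolds of superconformal simple type we deduce a sharp Noether inequality that does not involve the number of basic classes.
\end{abstract}
\maketitle

\section{Introduction}

The geography of a closed, oriented four-manifold $X$ is described by
\[
c_1^2(X):=2e(X)+3\sigma(X),\quad \chi_h(X):=\tfrac14(e(X)+\sigma(X)),\quad c(X):=\chi_h(X)-c_1^2(X).
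\]
In this article $X$ is called \emph{standard} if it is also smooth and connected, $b^+(X)$ is odd and at least three, and $H_1(X;\ZZ)=0$. (Feehan and Leness \cite{FL} allow torsion in $H_1$. If $H_1=0$ and $b^+$ is even, the Seiberg--Witten invariants vanish.) The lattice $H:=H^2(X;\ZZ)$ is unimodular, and the Seiberg--Witten invariant $\SW_X$ is an integer-valued function on its characteristic vectors. Its support $B(X)$ is the finite set of \emph{basic classes}. When $B(X)$ is non-empty, we let $P(X)\subset H\otimes\RR$ be its convex hull and put
\[
\vol(X):=\max\{\kappa^2:\kappa\in P(X)\}.
\]

We call $\eps\in H$ an \emph{exceptional class} if $\eps^2=-1$ and $2\eps$ is a difference of two basic classes. We say that $X$ is \emph{SW-minimal} if it has no exceptional class, that is, if $(K-K')^2\ne-4$ for all $K,K'\in B(X)$. In view of the blow-up formula, this is the usual test by which a four-manifold is shown to be minimal or irreducible.

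\begin{thm}\label{thm:main}
Let $X$ be a standard four-manifold with $B(X)\neq\emptyset$. Then there are pairwise orthogonal exceptional classes $\eps_1,\dots,\eps_r$, with $r\ge0$, such that
\begin{equation}\label{eq:main}
c_1^2(X)+r=\vol(X)\ge0.
\end{equation}
If $X$ is SW-minimal, then
\begin{equation}\label{eq:nef}
c_1^2(X)\ge0\qquad\text{and}\qquad |K\cdot K'|\le c_1^2(X)\quad\text{for all }K,K'\in B(X).
\end{equation}
\end{thm}

For a complex surface, $r$ is the number of blow-ups needed to reach $X$ from its minimal model, and $\vol(X)$ is $c_1^2$ of that model. Theorem \ref{thm:main} says that this arithmetic survives on a smooth manifold, with no complex or symplectic structure. We derive it from the following restriction on the shape of $P(X)$.

\begin{thm}\label{thm:edge}
Let $X$ be a standard four-manifold. Every basic class has square $c_1^2(X)$, and the endpoints $K,K'$ of any edge of $P(X)$ satisfy $(K-K')^2\ge-4$.
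\end{thm}

Neither theorem depends on the gluing hypothesis \cite[Hypothesis 2.5]{FL}. The first assertion of Theorem \ref{thm:edge} is the Seiberg--Witten simple type condition \cite[Conjecture 1.6.2]{KM}; see \cite{KKNY,KNY} for earlier partial results. It comes out of the argument for the edges, so we need not assume it.

\subsection{Background and applications}
Taubes \cite{Tau} used pseudoholomorphic curves to prove that $c_1^2\ge0$ for a minimal symplectic four-manifold with $b^+>1$. Stern asked whether a simply connected, irreducible, smooth four-manifold can have $c_1^2<0$ \cite[Problem 5]{St}. By Theorem \ref{thm:main}, no manifold with $b^+>1$ whose irreducibility is established by the test above can be an example. We do not prove that exceptional classes are represented by spheres, so we do not settle Stern's problem itself. A manifold with even intersection form is automatically SW-minimal, but the theorem applies equally to odd forms.

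The previously known lower bounds in the smooth category depend on the number of basic classes. Following Mari\~no, Moore, and Peradze \cite{MMP}, $X$ has \emph{superconformal simple type} if, for characteristic $w$ and all $h\in H\otimes\RR$,
\begin{equation}\label{eq:scst}
\sum_{K\in B(X)}(-1)^{(w^2+w\cdot K)/2}\,\SW_X(K)\,(K\cdot h)^i=0\qquad(0\le i\le c(X)-4).
\end{equation}
Under their gluing hypothesis, Feehan and Leness \cite[Theorem 1.1]{FL} prove \eqref{eq:scst} for all standard manifolds of simple type, extending \cite{FKLM}. It implies the bound $|B(X)/\pm1|\ge[c(X)/2]$ conjectured by Fintushel and Stern \cite{FSCan}. That bound allows $c_1^2$ to be arbitrarily negative when there are many basic classes.

The maximum of the intersection form on such a convex hull was introduced by LeBrun \cite{LeB}, for monopole classes, in connection with curvature estimates. When it vanishes, the basic classes are arranged much as on a blown-up elliptic surface.

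\begin{cor}\label{cor:elliptic}
Let $X$ be a standard four-manifold with $B(X)\ne\emptyset$ and $\vol(X)=0$, and put $r=-c_1^2(X)$. There are orthogonal exceptional classes $\eps_1,\dots,\eps_r$ and an isotropic sublattice $I$ orthogonal to them such that every basic class has the form $\kappa\pm\eps_1\pm\dots\pm\eps_r$ with $\kappa\in I$.
\end{cor}

In the absence of isotropic differences of basic classes, we obtain a Noether inequality.

\begin{cor}\label{cor:Noether}
Let $X$ be a standard, SW-minimal four-manifold of superconformal simple type. Suppose there is a basic class $K$ with $(K-K')^2\ne0$ for every other basic class $K'$. Then
\begin{equation}\label{eq:Noether}
c_1^2(X)\ge\tfrac12\chi_h(X)-1.
\end{equation}
Equality is attained by simply connected manifolds for every value $c_1^2\ge0$.
\end{cor}

This corollary is the only place where \eqref{eq:scst} is used.

\subsection{Outline}
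We follow the plan, due to Pidstrigatch and Tyurin \cite{PT} and Okonek and Teleman \cite{OT} and developed by Feehan and Leness, of localizing a circle action on a moduli space of non-abelian monopoles. In Section \ref{sec:prelim} we use two spinors, so that the fixed points are \emph{pairs} of Seiberg--Witten monopoles. Equations with several spinors appear in \cite{BW,DGP}, and our fixed loci are modeled on those of Quot schemes of surfaces \cite{OP}. We gauge the phase of one spinor, which makes the quadratic term proper. We also switch off part of that term when the other spinor vanishes, a variant of a deformation used by Zentner \cite{Z}.

In Section \ref{sec:thick} we compactify while forgetting the positions of the bubbles, as in \cite{Sed}. The lower levels then have codimension at least four. Transversality is replaced by a direct limit over finite-dimensional families of perturbations, in the spirit of \cite{GG}. In Section \ref{sec:vanish} we show that a fixed locus with vanishing Seiberg--Witten invariant contributes nothing, at any level. This is the analogue for our equations of the vanishing asserted in \cite[Conjecture 3.1]{FKLM}. In Section \ref{sec:leading} we show that a single remaining fixed locus in the top level would give a non-zero contribution with nothing to cancel it. In Section \ref{sec:main} we produce such a locus from an edge of $P(X)$ and prove the results above.

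\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a standard four-manifold with a fixed Riemannian metric. Homology and cohomology of moduli spaces have real coefficients.

\subsection{Seiberg--Witten invariants}
For a characteristic $K\in H$, put $d(K):=(K^2-c_1^2(X))/8$. Let $\sB(K)$ be the space of gauge equivalence classes of pairs, consisting of a spin$^c$ connection and a non-zero positive spinor, for the spin$^c$ structure with first Chern class $K$. It has the homotopy type of $\CC\mathbb P^\infty$. For a generic perturbation, the Seiberg--Witten moduli space $M_K\subset\sB(K)$ is a closed, oriented manifold of dimension $2d(K)$. Its homology class is $\SW_X(K)$ times the standard generator. In particular $[M_K]=0$ if $K\notin B(X)$. We have $B(X)=-B(X)$, and $d(K)\ge0$ for $K\in B(X)$.

The blow-up formula \cite[Theorem 1.4]{FSImm} states that the basic classes of $X\#n\overline{\CC\mathbb P}{}^2$ are exactly the classes
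\begin{equation}\label{eq:blowup}
K+\sum_{i=1}^n(2j_i+1)e_i,\qquad K\in B(X),\quad j_i\in\ZZ,\quad d(K)-\sum_{i=1}^n\frac{j_i(j_i+1)}2\ge0,
\end{equation}
where the $e_i$ are dual to the exceptional spheres. The last quantity in \eqref{eq:blowup} is the value of $d$ on the class in question.

\subsection{Monopoles with two spinors}

\subsubsection{The equations}
Fix characteristic classes $K_1,K_2$ with $d(K_1)=d(K_2)=0$ and a class $w\in H$, and set
\begin{equation}\label{eq:nu}
\nu:=-\tfrac12\,w\cdot(K_1+K_2)\in\ZZ.
\end{equation}
Let $W_i^\pm$ be spinor bundles with $c_1(W_i^+)=K_i-2w$, with fixed spin$^c$ connections. Fix a Hermitian line bundle with first Chern class $w$ and a connection on it. For $\ell\ge0$, let $E_\ell$ be the rank-two Hermitian bundle with this determinant and $c_2(E_\ell)=-\ell$. Thus $p_1(\su(E_\ell))=w^2+4\ell$. We call $\ell$ the \emph{level}.

Let $\sC_\ell$ be the space of quadruples $z=(A,b,\Phi_1,\Phi_2)$ of Sobolev class $L^6_1$. Here $A$ is a unitary connection on $E_\ell$ inducing the fixed connection on the determinant, $b$ is an imaginary one-form with $d^*b=0$, and $\Phi_i$ is a section of $W_i^+\otimes E_\ell$. The gauge group $\sG_\ell$ is the product of the group of $L^6_2$ unitary automorphisms of determinant one and a constant $U(1)$ that multiplies $\Phi_1$. It acts freely where both spinors are non-zero, and we denote the quotient of that open set by $\sB_\ell$. A second circle, $T$, acts by multiplying $\Phi_2$.

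Write $\rho$ for Clifford multiplication, normalized on two-forms so that the twisting curvature $F$ enters the Weitzenb\"ock formula as $\rho(F^+)$. Give $\su(2)$ the norm in which $\operatorname{diag}(i,-i)$ has length one. Define $\mu(\Phi)\in\Lambda^+\otimes\su(E_\ell)$ and $\tau(\Phi)\in i\Lambda^+$ by
\[
\langle\mu(\Phi),\xi\rangle=\langle\rho(\xi)\Phi,\Phi\rangle,\qquad
\langle\tau(\Phi),\zeta\rangle=\langle\rho(\zeta)\Phi,\Phi\rangle .
\]
Fix a non-zero harmonic form $\eta\in i\Omega^+(X)$, and let $\chi$ be the function $|\Phi_2|^2/(1+|\Phi_2|^2)$ on $X$. Our equations are
\begin{equation}\label{eq:monopole}
\begin{aligned}
(F_A^+)_0-\mu(\Phi_1)-\mu(\Phi_2)&=0,&\qquad D_A\Phi_1+\rho(b)\Phi_1&=0,\\
d^+b-\chi\,\tau(\Phi_1)-\eta&=0,& D_A\Phi_2&=0,
\end{aligned}
\end{equation}
where the subscript $0$ denotes the trace-free part. We write them as $\fS(z)=0$, where $\fS:\sC_\ell\to\sY_\ell$ is a $\sG_\ell\times T$-equivariant map to a space of $L^6$ sections. If either spinor vanishes identically, then \eqref{eq:monopole} gives $d^+b=\eta$, which is impossible. Hence every solution defines a point of $\sB_\ell$.

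\begin{lem}\label{lem:proper}
Put $|\Phi|^2=|\Phi_1|^2+|\Phi_2|^2$. There are constants $c_0,C>0$ such that, pointwise,
\[
|\mu(\Phi_1)+\mu(\Phi_2)|^2+\chi|\tau(\Phi_1)|^2\ge c_0|\Phi|^4-C.
\]
\end{lem}

\begin{proof}
The representation $\CC^2\otimes\CC^2$ of $SU(2)\times SU(2)$ is $\RR^4\otimes\CC$. In this model $\Lambda^+\otimes\su(2)$ acts by the real, symmetric, trace-free matrices, and $i\Lambda^+$ acts by $i$ times the self-dual skew matrices. Write $\Phi_j=p_j+iq_j$ with $p_j,q_j\in\RR^4$. Up to constants, $\mu(\Phi_j)$ is the trace-free part of $p_jp_j^t+q_jq_j^t$, and $\tau(\Phi_j)$ is the self-dual part of $p_j\wedge q_j$.

Suppose $\mu(\Phi_1)+\mu(\Phi_2)=0$ and $\Phi\ne0$. The square matrix $M$ with columns $p_1,q_1,p_2,q_2$ has $MM^t$ a positive scalar, so its columns are orthogonal and of equal length. Thus $\Phi_2\ne0$. Also $\tau(\Phi_1)\neq0$, because a non-zero decomposable two-vector has non-zero self-dual part. Consequently the homogeneous function
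\[
|\mu(\Phi_1)+\mu(\Phi_2)|^2+|\Phi_2|^2|\Phi|^{-2}|\tau(\Phi_1)|^2
\]
is positive on the unit sphere. Since $\chi\ge\frac12|\Phi_2|^2|\Phi|^{-2}$ when $|\Phi|\ge1$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:index}
The section $\fS$ over $\sB_\ell$ is Fredholm of index $2\nu-4\ell$, and its determinant line is orientable.
\end{lem}

\begin{proof}
Modulo compact operators, the linearization is the sum of the anti-self-duality operator on $\su(E_\ell)$, its abelian counterpart, and two complex Dirac operators. The first two have indices $-2(w^2+4\ell)-6\chi_h$ and $-2\chi_h$. Because $K_i^2-\sigma(X)=8\chi_h$, the Dirac operators have complex indices
\[
\tfrac14\big(w^2+4\ell+(K_i-w)^2-\sigma(X)\big)=2\chi_h+\ell+\tfrac12(w^2-K_i\cdot w).
\]
The total real index is $2\nu-4\ell$. The determinant line of the anti-self-duality operator is orientable by \cite{Don}, the abelian operator is constant, and the Dirac operators are complex linear.
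\end{proof}

\subsubsection{Fixed points of the circle action}
Suppose $[z]\in\sB_\ell$ is fixed by $T$. An element $\lambda\ne\pm1$ of $T$ then acts on $z$ as a gauge transformation. This transformation is parallel and has eigenvalues $\lambda^{\pm1}$. It gives a parallel splitting $E_\ell=L\oplus L'$, and each spinor takes values in one summand. Conversely, every such configuration is fixed.

Let $L$ be the summand containing $\Phi_1$, and write $c_1(L)=w+x$, so that $c_1(L')=-x$. Then $\ell=x^2+x\cdot w$. We say that the point has type I if $\Phi_2$ takes values in $L$, and type II otherwise. The components $\sB_\alpha$ of the fixed set are indexed by pairs $\alpha$ consisting of a type and a class $x$ with $x^2+x\cdot w\ge0$. Taking the induced connections on the two spinor bundles gives
\begin{equation}\label{eq:fixed}
\sB_\alpha\cong\sB(K_\alpha')\times\sB(K_\alpha''),\qquad
(K'_\alpha,K''_\alpha)=
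\begin{cases}(K_1+2x,\ K_2+2x)&\text{in type I},\\ (K_1+2x,\ K_2-2w-2x)&\text{in type II}.\end{cases}
\end{equation}
Over $\sB_\alpha$, the section $\fS$ takes values in the $T$-invariant subbundle, and it is a Fredholm section of that subbundle.

Recall that an oriented Fredholm section with compact zero set has an Euler class in the homology of the base. It is represented by the zero set of a small generic perturbation and is invariant under homotopies with compact zero set (see, for example, \cite{CMS}).

\begin{lem}\label{lem:abelian}
The zero set of $\fS$ on $\sB_\alpha$ is compact, and the Euler class is $\pm[M_{K'_\alpha}]\times[M_{K''_\alpha}]$.
\end{lem}

\begin{proof}
Let $F_1,F_2$ be the curvatures of the line bundle connections twisting $W_1,W_2$, and put $\tau_i=\tau(\Phi_i)$. Let $\epsilon=1$ in type I and $\epsilon=-1$ in type II. For suitable fixed forms $\eta_i(0)$, the curvature equations in \eqref{eq:monopole} are the case $s=0$ of
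\begin{align*}
F_1^+&=(1+(1-s)\chi)\tau_1+(1-s)\epsilon\tau_2+\eta_1(s),\\
F_2^+&=(1-s)\epsilon\tau_1+\tau_2+\eta_2(s).
\end{align*}
At $s=1$ we have two uncoupled Seiberg--Witten systems. The quartic term in the Weitzenb\"ock formula is
\[
(1-s)\big(|\tau_1+\epsilon\tau_2|^2+\chi|\tau_1|^2\big)+s\big(|\tau_1|^2+|\tau_2|^2\big).
\]
By Lemma \ref{lem:proper}, it is at least $c_0'|\Phi|^4-C$ for some $c_0'>0$, uniformly in $s\in[0,1]$. The usual abelian compactness argument therefore applies to the whole family.

It remains to exclude solutions with a vanishing spinor. If $\Phi_1=0$, then $F_1^+-(1-s)\epsilon F_2^+=\eta_1-(1-s)\epsilon\eta_2$. If $\Phi_2=0$, then $\chi=0$ and the same relation holds with the indices exchanged. The harmonic parts of the $F_i$ are fixed by topology, so each relation imposes $b^+\ge3$ conditions on $(\eta_1(s),\eta_2(s))$. Neither holds at $s=0$, and a generic path avoids both.
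\end{proof}

\subsubsection{Compactness}
We say that $z_n\in\sC_\ell$ \emph{converges weakly} to $z\in\sC_{\ell'}$ if two conditions hold. First, $\|\Phi_n\|_{L^{12}}$ and $\|b_n\|_{L^6_1}$ are bounded. Second, there are a finite set $\Sigma\subset X$ and gauge isomorphisms $E_\ell\to E_{\ell'}$ over $X\setminus\Sigma$ under which $z_n\to z$ weakly in $L^6_1$ on compact subsets of $X\setminus\Sigma$. We use these isomorphisms to compare sections almost everywhere on $X$. In particular, the spinors and the forms $b_n$ converge in $L^4(X)$.

\begin{prop}\label{prop:compact}
Let $z_n\in\sC_{\ell_n}$ be a sequence with $\fS(z_n)$ bounded in $L^6$. After passing to a subsequence, $\ell_n=\ell$ is constant and $z_n$ converges weakly to some $z\in\sC_{\ell'}$ with $\ell'\ge\ell$. If $\ell'=\ell$, we may take $\Sigma=\emptyset$. If in addition $\fS(z_n)$ converges in $L^6$, then $z_n\to z$ in $L^6_1$ modulo gauge.
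\end{prop}

\begin{proof}
Drop the index $n$ and put $y=\fS(z)$. Pair the Weitzenb\"ock formula for $\Phi=(\Phi_1,\Phi_2)$ with $|\Phi|^8\Phi$ and integrate by parts. Lemma \ref{lem:proper} gives
\[
\int_X|\Phi|^8|\nabla\Phi|^2+c_0|\Phi|^{12}\le C\int_X|\Phi|^8+(1+|y|)|\Phi|^{10}+|y|\,|\Phi|^8|\nabla\Phi|.
\]
By Young's inequality, $\int|\Phi|^{12}\le C(1+\int|y|^6)$. Hence $F_A^+$ and $d^+b$ are bounded in $L^6$, and $b$ is bounded in $L^6_1$. The Chern--Weil formula now bounds $\ell$ and $\|F_A\|_{L^2}$.

We apply Uhlenbeck's theorems \cite{U1,U2} in the following standard form (compare \cite[\S4.4]{DK} and \cite{Kr}). A sequence of connections with $F$ bounded in $L^2$ and $F^+$ bounded in $L^6$ has a subsequence that converges modulo gauge, weakly in $L^6_1$, on compact subsets of the complement of the finite set $\Sigma$ where curvature concentrates. The limit extends to an $L^6_1$ connection on a bundle over $X$ with the same determinant.

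Since $|F^+|^2$ does not concentrate, each point of $\Sigma$ carries away a positive amount of $c_2$. The limit bundle is therefore $E_{\ell'}$ with $\ell'\ge\ell$, and equality holds only if $\Sigma$ is empty. The Dirac equations bound the spinors in $L^6_1$ away from $\Sigma$. The limiting spinors lie in $L^{12}$ and solve Dirac equations with right-hand side in $L^6$. A cutoff argument shows that these equations hold across $\Sigma$, so the spinors lie in $L^6_1(X)$.

If $\Sigma=\emptyset$, the convergence is uniform. The last assertion then follows from the elliptic estimate, in Coulomb gauge relative to the limit.
\end{proof}

\section{Thickened moduli spaces}\label{sec:thick}

\subsection{Perturbations}
We need perturbations that are defined on all levels at once and are continuous under weak convergence.

\begin{defn}
A \emph{family} consists of a finite-dimensional, oriented, orthogonal representation $V$ of $T$ and smooth, $\sG_\ell\times T$-equivariant maps $\pi:V\times\sC_\ell\to\sY_\ell$, for all $\ell\geq0$, such that:
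\begin{enumerate}
\item $\pi(0,z)=0$, and the derivative of $\pi$ is everywhere a compact operator;
\item $\pi(v,z)$ is bounded in $L^6$ when $v$ is bounded;
\item if $v_n\to v$ and $z_n\to z$ weakly, then $\pi(v_n,z_n)\to\pi(v,z)$ in $L^6(X)$.
\end{enumerate}
The family is \emph{linear} if it is linear in $v$. An \emph{enlargement} of $\pi$ is a family of the form $\pi(v,z)+\pi''(v'',z)$ on $V\oplus V''$, where $\pi''$ is a family.
\end{defn}

To construct families, we transfer sections from one configuration to another. Let $z'\in\sC_{\ell'}$ have both spinors non-zero, and let $z\in\sC_\ell$ be arbitrary. The real multiples of the isometries of determinant one form a real subbundle of rank four in $\operatorname{Hom}(E_{\ell'},E_\ell)$. It is preserved by the connection induced by $A'$ and $A$. We give it the norm for which $|g\Phi|=|g||\Phi|$. Let $g=g(z',z)$ be the section of this subbundle minimizing
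\[
\|\nabla g\|_{L^2}^2+\|g\Phi_2'-\Phi_2\|_{L^2}^2,
\]
and put $u=u(z',z):=(\Phi_1,g\Phi_1')_{L^2}/\|\Phi_1'\|_{L^2}^2\in\CC$.

\begin{lem}\label{lem:transfer}
The pair $(g,u)\in L^6_2\times\CC$ is well defined, smooth in $(z',z)$, gauge equivariant in each variable, and equal to $(1,1)$ when $z=z'$. We have $\|g\|_{L^\infty}\le C\|\Phi_2\|_{L^4}$, where $C$ is locally uniform in $z'$. If $z_n'\to z'$ in $L^6_1$ and $z_n\to z$ weakly, then $g_n\to g$ in measure and $u_n\to u$.
\end{lem}

\begin{proof}
The Euler--Lagrange equation is $(\nabla^*\nabla+|\Phi_2'|^2)g=h$, where $h$ is pointwise bilinear in $\Phi_2'$ and $\Phi_2$, and $|h|\le|\Phi_2'||\Phi_2|$. Because $\Phi_2'\ne0$, the operator is positive, and so is an isomorphism $L^6_2\to L^6$. This proves the first sentence. Kato's inequality and the maximum principle give $|g|\le(d^*d+|\Phi_2'|^2)^{-1}|h|$, which yields the $L^\infty$ bound.

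Along a sequence as in the statement, $g_n$ is bounded in $L^\infty$, and $\nabla g_n$ is bounded in $L^2$ by minimality. Every subsequence therefore has a further subsequence converging almost everywhere to a bounded weak solution, of finite energy, of the limiting equation on $X\setminus\Sigma$. Points have zero capacity, so this is a solution on $X$. By uniqueness it equals $g$. The convergence of $u_n$ follows.
\end{proof}

Define $\Gamma(z',z):\sY_{\ell'}\to\sY_\ell$ by
\[
\Gamma(z',z)(\xi,\zeta,\Psi_1,\Psi_2):=(g\xi g^*,\ \zeta,\ ug\Psi_1,\ g\Psi_2),
\]
where $\xi,\zeta$ are the two curvature components and $\Psi_1,\Psi_2$ are the two spinor components. This map is gauge equivariant in each variable, $\Gamma(z,z)$ is the identity, and $\Gamma(\lambda z',\lambda z)=\lambda\Gamma(z',z)\lambda^{-1}$ for $\lambda\in T$.

Let $\beta(z)$ be a smooth, compactly supported function of $\|\Phi\|_{L^4}^4$. It can be chosen equal to one on any given bounded set. For $y'\in\sY_{\ell'}$, the section
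\begin{equation}\label{eq:section}
\varsigma(z):=\beta(z)\,\Gamma(z',z)y'
\end{equation}
is bounded in $L^6$. It is continuous under weak convergence, by Lemma \ref{lem:transfer} and dominated convergence. Its derivative is compact because $L^6_2\subset C^0$ is compact. The same statements hold when $(z',y')$ varies smoothly over a compact parameter set.

\subsection{The moduli space of a family}
For a family $\pi$, put
\[
\sM(\pi):=\coprod_{\ell\ge0}\{(v,[z])\in V\times\sB_\ell:\fS(z)+\pi(v,z)=0\}.
\]
We write $\sM(0)$ when $V=0$. Let $F(\pi)$ be the fixed set of $T$, and let $N(\pi)$ be its complement. Let $F_\alpha(\pi):=\sM(\pi)\cap(V^T\times\sB_\alpha)$, where $V^T$ is the invariant subspace of $V$.

\begin{lem}\label{lem:topology}
The set $\sM(\pi)$ has a locally compact, metrizable topology in which convergence is weak convergence along subsequences, and for which $v$ and the action of $T$ are continuous. Moreover:
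\begin{enumerate}
\item $\sM(0)=v^{-1}(0)$ is compact;
\item the union of the levels $0,\dots,\ell$ is open, and level $\ell$ has the topology induced from $V\times\sB_\ell$;
\item each $F_\alpha(\pi)$ is open and closed in $F(\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Using $L^2$ norms, define
\[
\Delta(z',z):=\|g\Phi_2'-\Phi_2\|+\|ug\Phi_1'-\Phi_1\|+\big\||g|-1\big\|+\big||u|-1\big|+\|b-b'\|.
\]
If $g\Phi_2'=\Phi_2$, the Euler--Lagrange equation shows that $g$ is parallel. Hence $\Delta(z',z)=0$ exactly when $z$ and $z'$ are gauge equivalent. As $\Delta$ is continuous in $z'$, the functions $\Delta(z',\cdot)$ separate points when $z'$ ranges over a countable dense subset of $\coprod\sB_\ell$. Give $\sM(\pi)$ the metrizable topology defined by these functions together with $v$ and $\|\Phi_i\|_{L^2}$.

By Lemma \ref{lem:transfer}, weakly convergent sequences converge in this topology. By Proposition \ref{prop:compact} and the definition of a family, any sequence of solutions with $v$ bounded has a subsequence converging weakly to a solution, possibly with a vanishing spinor. It follows that the sets $\{|v|\le R,\ \|\Phi_i\|_{L^2}\ge1/R\}$ are compact, and that every subsequence of a convergent sequence has a further subsequence converging weakly to the same limit. This proves local compactness and the continuity of the action, and (2) follows from Proposition \ref{prop:compact}. Assertion (1) holds because no solution of \eqref{eq:monopole} has a vanishing spinor.

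For (3), consider fixed points with $v$ bounded. The self-dual curvature of $L$ is bounded in $L^6$, so the self-dual part of the class $w+2x$ is bounded. Since $(w+2x)^2\ge w^2$, only finitely many $\alpha$ occur. For fixed $\alpha$, the whole curvature of $L$ is bounded in $L^6$ by Hodge theory. There is thus no bubbling, and $F_\alpha(\pi)$ is closed.
\end{proof}

A point of $\sM(\pi)$ is \emph{regular} if the linearization of $\fS+\pi$ in $(v,z)$ is surjective. By Lemma \ref{lem:index}, the regular points in level $\ell$ form an oriented manifold of dimension $\dim V+2\nu-4\ell$, open in that level. A regular point remains regular in any enlargement, and the new coordinate $v''$ is a submersion there.

\begin{lem}\label{lem:regular}
Any compact subset of one level of $\sM(\pi)$ consists of regular points in some enlargement by a linear family.
\end{lem}

\begin{proof}
Let $\varsigma$ be as in \eqref{eq:section}, with $\beta(z')=1$. Let $V''$ be the space of real trigonometric polynomials of degree at most $k$ on $T$, with $T$ acting by translation. Then
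\[
\pi''(v'',z):=\int_Tv''(\lambda)\,\lambda^{-1}\varsigma(\lambda z)\,d\lambda
\]
is a linear family. If $v''$ is the $k$-th Fej\'er kernel, then $\pi''(v'',z')\to y'$ as $k\to\infty$. The values of linear families at $z'$ are therefore dense in $\sY_{\ell'}$, and finitely many of them span the cokernel at a given solution. Surjectivity is an open condition, so the lemma follows by compactness.
\end{proof}

\subsection{Cohomology classes and integration}
For a locally compact $T$-space $Y$, let $H^i_c(Y)$ denote the compactly supported \v Cech cohomology of $(Y\times S^{2k+1})/T$, for $k\gg i$. It is a module over $H^*(BT)=\RR[t]$. We use the following standard properties.

An invariant closed subset gives a long exact sequence, with connecting map $\delta$. The group $H_c^i(Y)$ is the direct limit of the groups of the relatively compact, invariant, open subsets of $Y$. If $Y$ is an oriented manifold with finite stabilizers, then $H_c^i(Y)=0$ for $i\ge\dim Y$. In that case there is also an integral on $H_c^{\dim Y-1}(Y)$: multiply a basic form by a connection form and integrate over $Y$.

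Let $\pi'$ be an enlargement of $\pi$. Let $Y'\subset\sM(\pi')$ be invariant and locally closed, and put $Y=Y'\cap\{v''=0\}$. By continuity of \v Cech cohomology, a class on $Y$ extends to $Y'\cap\{|v''|\le\epsilon\}$ for small $\epsilon$. Multiplying by the equivariant Thom class of the $\epsilon$-ball in $V''$ and extending by zero gives a \emph{push-forward}
\[
H^i_c(Y)\to H_c^{i+\dim V''}(Y').
\]
These maps are compatible with composition and, up to sign, with the long exact sequences. On regular points they are the Gysin maps, so they preserve integrals up to sign. We say that a class \emph{dies} if its push-forward to some enlargement is zero.

Let $R(\pi)$ be the manifold of regular points in level zero. It is open in $\sM(\pi)$. The next lemma takes the place of a fundamental class on the compactification.

\begin{lem}\label{lem:integral}
Let $n=\dim V$, and suppose $y\in H_c^{n+2\nu-1}(R(\pi)\cap N(\pi))$ has non-zero integral. Then the image of $y$ in $H_c^{n+2\nu-1}(N(\pi))$ is non-zero.
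\end{lem}

\begin{proof}
Let $N_\ell$ denote level $\ell$ of $N(\pi)$, and let $N_{\ge1}$ be the union of the positive levels.

We first claim that every class in $H_c^{n+2\nu-2}(N_\ell)$ dies when $\ell\ge1$. Such a class comes from a relatively compact open set, which we may assume regular by Lemma \ref{lem:regular}. But the regular part of $N_\ell$ has finite stabilizers and dimension $n+2\nu-4\ell$, so its cohomology in this degree is zero.

It follows that every class in $H_c^{n+2\nu-2}(N_{\ge1})$ dies. Indeed, the class comes from the open subset $N_1\cup\dots\cup N_\ell$ for some $\ell$. Its restriction to the closed subset $N_\ell$ dies, so after an enlargement it comes from $N_1\cup\dots\cup N_{\ell-1}$. We continue by induction.

Now suppose that $y$ maps to zero on $N(\pi)$. By exactness, its image on $N_0$ is $\delta$ of a class in $H_c^{n+2\nu-2}(N_{\ge1})$, and so it dies. After an enlargement, $y$ therefore maps to zero on $N_0$, and hence on some relatively compact open subset of $N_0$. Make that subset regular by a further enlargement. The push-forward of $y$ is then zero on the regular part of $N_0$. This contradicts the preservation of its integral.
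\end{proof}

Let $\theta(\pi)\in H^n_c(\sM(\pi))$ be the push-forward of the class $1$ on the compact space $\sM(0)$. Put $n_0=\dim V^T$. The same construction in ordinary cohomology, applied to $v:F_\alpha(\pi)\to V^T$, gives a class $\theta_\alpha(\pi)$ of degree $n_0$ with compact support on $F_\alpha(\pi)$. It is zero when $F_\alpha(0)$ is empty, which is the case for all but finitely many $\alpha$.

The Thom class of $V$ restricts on $V^T$ to the product of the Thom class of $V^T$ and the Euler class of $V/V^T$. Writing $n=n_0+2q$, we obtain
\begin{equation}\label{eq:restrict}
\theta(\pi)|_{F(\pi)}=a\,t^q\sum_\alpha\theta_\alpha(\pi),\qquad a\neq0.
\end{equation}

\begin{rmk}\label{rmk:cycle}
Suppose that $F_\alpha(0)$ consists of regular points. Then $F_\alpha(\pi)$ is a manifold near $F_\alpha(0)$, and it is orientable because $\sB_\alpha$ is simply connected. Take a relatively compact neighborhood of $F_\alpha(0)$ in this manifold and a sufficiently small regular value $v_0\in V^T$ of $v$. The fiber $Z_\alpha$ over $v_0$ is a closed, oriented manifold, and $\theta_\alpha(\pi)$ is its Poincar\'e dual, extended by zero. By Lemma \ref{lem:abelian},
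\[
[Z_\alpha]=\pm[M_{K'_\alpha}]\times[M_{K''_\alpha}]\in H_*(\sB_\alpha).
\]
\end{rmk}

\section{Vanishing contributions}\label{sec:vanish}

A Seiberg--Witten moduli space may be non-empty even though its invariant is zero, and the corresponding fixed points may lie in a lower level. We dispose of them by making a null-homology part of the moduli space.

\begin{prop}\label{prop:vanish}
If $K'_\alpha$ or $K''_\alpha$ is not a basic class, then $\theta_\alpha(\pi)=0$ for some family $\pi$, and hence for all its enlargements.
\end{prop}

\begin{proof}
By Lemma \ref{lem:regular}, there is a linear family $\pi$ for which $F_\alpha(0)$ is regular. Let $v_0$ and $Z=Z_\alpha\subset\sB_\alpha$ be as in Remark \ref{rmk:cycle}. By hypothesis, $[Z]=0$ in $H_*(\sB_\alpha)$.

There are an open set $S\subset\RR^k$, a smooth embedding $j:Z\to S$, and a smooth map $f:S\to\sB_\alpha$ such that $f\circ j$ is the inclusion and $j_*[Z]=0$ in $H_*(S)$. To see this, realize a chain bounding $Z$ by a map from a finite complex containing $Z$. Embed the complex in $\RR^k$, smoothly on $Z$, extend the map to a neighborhood, and smooth it relative to $Z$.

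Choose a compact set $S_0\subset S$ containing $j(Z)$ and carrying a chain that bounds $j_*[Z]$. Let $\psi$ be a smooth function with compact support in $S$, equal to one on $S_0$. Choose the cutoff $\beta$ equal to one on $f(S_0)$. Let $T$ act trivially on $V''=\RR\times\RR^k$, and define
\[
\pi''(s,p,z):=-s\,\psi(p)\,\beta(z)\,\Gamma(f(p),z)\,\fS(f(p)).
\]
By gauge equivariance, this does not depend on the representative of $f(p)$. It is $T$-equivariant in $z$ because $f(p)$ is a fixed point. Thus $\pi''$ is a family, and
\[
\pi''(s,p,f(p))=-s\,\fS(f(p))\qquad(p\in S_0).
\]

Let $\pi'$ be the resulting enlargement of $\pi$, and write points of $F_\alpha(\pi')$ as $(v,s,p,z)$. For $z\in Z$, consider the two consecutive paths
\[
(v_0,\,0,\,s\,j(z),\,z)\qquad\text{and}\qquad((1-s)v_0,\,s,\,j(z),\,z),\qquad0\le s\le1.
\]
The first consists of solutions because $\pi''$ vanishes along it. Along the second, linearity of $\pi$ gives
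\[
\fS+\pi'=(1-s)\big(\fS(z)+\pi(v_0,z)\big)=0.
\]
These paths deform the inclusion $Z\subset F_\alpha(\pi')$ to the composite of $j$ with the map
\[
S_0\to F_\alpha(\pi'),\qquad p\mapsto(0,1,p,f(p)).
\]
Hence $Z$ bounds in a compact subset of $F_\alpha(\pi')$.

Make this subset regular by one more enlargement. The regular part of the new fixed locus is an oriented manifold in which $Z$ bounds. Gysin maps correspond to inclusions under Poincar\'e duality, so $\theta_\alpha$ is still the dual of $Z$, extended by zero. It therefore vanishes.
\end{proof}

\section{The top-level contribution}\label{sec:leading}

\begin{prop}\label{prop:key}
Let $X$ be a standard four-manifold, let $K_1,K_2\in B(X)$ satisfy $d(K_1)=d(K_2)=0$, and let $w\in H$. Assume that:
\begin{enumerate}
\item[(a)] the only $x\in H$ with $x^2+x\cdot w\ge0$ for which $K_1+2x$ and $K_2+2x$ are both basic is $x=0$;
\item[(b)] $K_1+K_2-2w$ is not a sum of two basic classes.
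\end{enumerate}
Then $w\cdot(K_1+K_2)\ge0$.
\end{prop}

\begin{proof}
Suppose not, so that $\nu\ge1$ in \eqref{eq:nu}. Let $\alpha_0$ be the index of type I with $x=0$. It lies in level zero. By \eqref{eq:fixed}, (a), and (b), it is the only index for which both $K'_\alpha$ and $K''_\alpha$ are basic.

Take the sum of the families given by Proposition \ref{prop:vanish} for the finitely many other indices with $F_\alpha(0)\neq\emptyset$, and then apply Lemma \ref{lem:regular}. We obtain a family $\pi$ such that $\theta_\alpha(\pi)=0$ for $\alpha\ne\alpha_0$ and $F_{\alpha_0}(0)$ is regular. Put $R=R(\pi)$ and $F_0=F_{\alpha_0}(\pi)\cap R$. Then $R$ has dimension $n+2\nu$, and $F_0$ is a union of components of its fixed set, of dimension $n_0$. By Remark \ref{rmk:cycle}, $\theta_{\alpha_0}(\pi)$ is the extension by zero of a compactly supported class $\omega$ of top degree on $F_0$, and
\begin{equation}\label{eq:count}
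\int_{F_0}\omega=\pm\SW_X(K_1)\,\SW_X(K_2)\neq0.
\end{equation}
Here $F_0$ is oriented by an orientation of the determinant line of the abelian equations on the connected space $\sB_{\alpha_0}$.

Using the connecting map for the pair $(R,R\cap F(\pi))$, define
\[
y:=\delta\big(t^{\nu+q-1}\omega\big)\in H_c^{n+2\nu-1}(R\cap N(\pi)).
\]
By \eqref{eq:restrict}, the extension of $t^{\nu+q-1}\omega$ to $F(\pi)$ is the restriction of the class $a^{-1}t^{\nu-1}\theta(\pi)$ on $\sM(\pi)$. (This is where we use $\nu\ge1$.) By exactness and naturality of $\delta$, the class $y$ maps to zero on $N(\pi)$. Lemma \ref{lem:integral} gives $\int y=0$.

We now compute this integral directly. Along $F_0$, the linearized equations split according to the weights of $T$. The summands of non-zero weight carry complex structures for which the weights are positive. The normal bundle of $F_0$ in $R$ is the kernel of the sum of these summands, and it has complex rank $q+\nu$. The multiplicity of each weight is the index of the corresponding operator. This index is constant on the connected space $V^T\times\sB_{\alpha_0}$, so the normal weights $k_1,\dots,k_{q+\nu}$ are the same on all components of $F_0$.

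Similarly, the orientation of the determinant line on $\sB_0$ and the complex orientation of these summands determine an orientation of the abelian determinant line on all of $\sB_{\alpha_0}$. Hence the orientation of $F_0$ induced from $R$ agrees with the one used in \eqref{eq:count}, up to a single overall sign.

By Stokes' theorem, $\int y$ is, up to sign, the integral of $t^{\nu+q-1}\omega$ over the quotient by $T$ of the normal sphere bundle of $F_0$. The fibers are weighted projective spaces of complex dimension $q+\nu-1$. Integrating along them gives
\[
\int y=\pm\frac{\SW_X(K_1)\,\SW_X(K_2)}{k_1\cdots k_{q+\nu}}\ne0,
\]
which is a contradiction.
\end{proof}

\section{Proof of the main result}\label{sec:main}

We first choose the data in Proposition \ref{prop:key} so as to isolate an edge of $P(X)$.

\begin{lem}\label{lem:edge}
Let $X$ be a standard four-manifold. Suppose that an edge of $P(X)$ contains no basic classes other than its endpoints $K,K'$, and that $d(K)=d(K')=0$. Then $(K-K')^2\ge-4$.
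\end{lem}

\begin{proof}
Put $\gamma=(K-K')/2\in H$, and suppose that $\gamma^2\le-2$. Let $m\ge1$ be the divisibility of $\gamma$. Then $\gamma^2<-m$: this is clear if $m=1$, and otherwise $\gamma^2\le-m^2<-m$.

Since $H$ is unimodular of rank at least three, infinitely many $w\in H$ satisfy $w\cdot\gamma=-m$. Choose one for which $2\gamma-2w$ is not a sum of two basic classes. Take $K_1=K$ and $K_2=-K'$. Then $K_1+K_2=2\gamma$, so hypothesis (b) of Proposition \ref{prop:key} holds.

Suppose that $K_1+2x$ and $K_2+2x$ are basic. Then $K+2x$ and $K'-2x$ are basic, and their midpoint lies on the edge. Since an edge is a face of $P(X)$, both lie on the edge, so $x=0$ or $x=-\gamma$. In the second case $x^2+x\cdot w=\gamma^2+m<0$. Thus hypothesis (a) holds. But $w\cdot(K_1+K_2)=-2m<0$, contradicting Proposition \ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Let $D$ be the maximum of $d$ on $B(X)$, and suppose that $D\ge1$. Let $\widetilde X$ be the blow-up of $X$ at $D+1$ points. On the basic classes \eqref{eq:blowup} of $\widetilde X$, the affine function $\sum j_i$ satisfies
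\[
\sum j_i\le\sum\tfrac12j_i(j_i+1)\le d(K)\le D.
\]
It equals $D$ exactly when $d(K)=D$, one of the $j_i$ is zero, and the others equal one. These classes have $d=0$. They span a face of $P(\widetilde X)$, which is the product of the convex hull of $\{K\in B(X):d(K)=D\}$ with a $D$-simplex.

The product of a vertex of the first factor with an edge of the simplex is an edge of $P(\widetilde X)$. It contains just two basic classes, and they differ by $2(e_i-e_j)$ for some $i\ne j$. This difference has square $-8$, contradicting Lemma \ref{lem:edge}. Hence $D=0$, and every basic class has square $c_1^2(X)$.

Now let $K,K'$ be the endpoints of an edge of $P(X)$, with $(K-K')^2<0$. The line through them meets the quadric $\{\kappa^2=c_1^2(X)\}$ only at $K$ and $K'$. Therefore Lemma \ref{lem:edge} applies, and $(K-K')^2\ge-4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\kappa\in P(X)$ with $\kappa^2=\vol(X)$. Since $P(X)$ is symmetric, it contains the origin, so $\vol(X)\ge0$. Let $G$ be the face of $P(X)$ containing $\kappa$ in its relative interior, and let $U$ be the vector space parallel to $G$. By maximality, $\kappa$ is orthogonal to $U$, and the intersection form is negative semidefinite on $U$. Let $U_0\subset U$ be its radical. Every point of $G$ is orthogonal to $U_0$.

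The edges of $G$ are edges of $P(X)$, and their half-differences $\gamma\in H$ span $U$. By Theorem \ref{thm:edge}, each has $\gamma^2\in\{0,-1\}$. Those with $\gamma^2=0$ lie in $U_0$, and the others are exceptional classes. The product of two of these exceptional classes is an integer, and it has absolute value at most one by the Cauchy--Schwarz inequality. They are therefore either orthogonal or equal up to sign modulo $U_0$. Choose one representative $\eps_i$ from each class up to sign modulo $U_0$. Then $\eps_1,\dots,\eps_r$ are pairwise orthogonal and give a basis of $U/U_0$.

We claim that
\begin{equation}\label{eq:cube}
K\cdot\eps_i=\pm1\quad\text{for every vertex $K$ of $G$ and every $i$.}
\end{equation}
For an edge from $K$ to $K+2\gamma$, the equality of the squares of the endpoints gives $K\cdot\gamma=-\gamma^2$. So if $\gamma\equiv\pm\eps_i$ modulo $U_0$, both endpoints pair to $\pm1$ with $\eps_i$. Along any other edge of $G$, the pairing with $\eps_i$ is constant. The edge graph of $G$ is connected and contains an edge of the first kind, so \eqref{eq:cube} follows.

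For a vertex $K$ of $G$, we have $K-\kappa\in U$, and $(K-\kappa)^2=-r$ by \eqref{eq:cube}. Hence
\[
c_1^2(X)=K^2=\kappa^2+(K-\kappa)^2=\vol(X)-r,
\]
which is \eqref{eq:main}.

If $X$ is SW-minimal, then $r=0$ and $c_1^2(X)=\vol(X)\ge0$. For $K,K'\in B(X)$, both points $\frac12(K\pm K')$ lie in $P(X)$. Thus $2c_1^2(X)\pm2K\cdot K'\le4c_1^2(X)$, which proves \eqref{eq:nef}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elliptic}]
In the preceding proof we may take $\kappa=0$. Then $G=P(X)$, and $U$ is the span of $B(X)$. For any basic class $K$, the integer $K\cdot\eps_i$ is odd because $K$ is characteristic, and it lies in $[-1,1]$ by \eqref{eq:cube}. So it equals $\pm1$. The class $K+\sum(K\cdot\eps_i)\eps_i$ lies in $U$ and is orthogonal to every $\eps_i$. It therefore lies in the isotropic sublattice $I=U_0\cap H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Noether}]
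Write $k=c_1^2(X)\ge0$. For $K'\in B(X)$ we have $K\cdot K'=k-2\gamma^2$, where $\gamma=(K-K')/2\in H$. By \eqref{eq:nef}, $0\le\gamma^2\le k$. By hypothesis, $\gamma^2=0$ only when $K'=K$. Hence the polynomial
\[
p(s)=\prod_{j=1}^k(s-k+2j)
\]
has degree $k$, and $p(K\cdot K')$ is non-zero for $K'=K$ and zero for every other basic class.

The sum in \eqref{eq:scst} also vanishes for $i=c(X)-3$, by parity \cite[Lemma 6.2]{FL}. If $k\le c(X)-3$, we may take $h=K$ and combine these identities with the coefficients of $p$. The result is $\SW_X(K)\,p(k)=0$, which is false. So $c(X)-2\le k$, and this is \eqref{eq:Noether}.

For sharpness we use the standard constructions of Fintushel and Stern. A K3 surface contains three disjoint nuclei \cite{GM}. Form a chain of $n+1$ K3 surfaces by fiber sums along tori $T_1,\dots,T_n$, using two different nuclei in each interior summand. The resulting manifold is simply connected, has $\chi_h=2n+2$ and $c_1^2=0$, and has Seiberg--Witten series $\pm\prod_i(e^{T_i}-e^{-T_i})^2$ \cite{FSKnots}. The sections of the nuclei join to form disjoint spheres $S_i$ with $S_i^2=-4$ and $S_i\cdot T_j=\delta_{ij}$.

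Let $X_n$ be the rational blow-down of all these spheres. It is simply connected, because the meridian of $S_i$ bounds a disk in a cusp fiber. It has $\chi_h=2n+2$ and $c_1^2=n$. By \cite{FSRat}, its basic classes come from those with pairing $\pm2$ on every $S_i$, and they have the same invariants. Its Seiberg--Witten series is thus
\[
\pm\prod_{i=1}^n(e^{\kappa_i}+e^{-\kappa_i}),\qquad\kappa_i=2T_i+\tfrac12S_i,\qquad\kappa_i\cdot\kappa_j=\delta_{ij}.
\]
All differences of distinct basic classes have positive square. Inserting the signs in \eqref{eq:scst} turns this series into $\pm\prod(e^{\kappa_i}-e^{-\kappa_i})$, which vanishes to order $n=c(X_n)-2$. So $X_n$ satisfies the hypotheses of the corollary and gives equality in \eqref{eq:Noether}.
\end{proof}

\end{document}
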